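\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A uniform bound for the essential resonance of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of essential components of the resonance variety of a complex hyperplane arrangement is bounded by an absolute constant. The proof rests on a Hodge index inequality comparing holomorphic $1$-forms with different characters on a Kummer cover.
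\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a central complex hyperplane arrangement with complement $M(\A)$. A basic invariant of the group $\pi_1(M(\A))$ is the \emph{resonance variety}
\[
\RR(\A)\coloneqq\bigl\{a\in H^1(M(\A),\C): a\cup b=0 \text{ for some } b\notin\C a\bigr\}\cup\{0\}\subseteq\C^{\A}.
\]
It is a finite union of linear subspaces. A component is called \emph{essential} if it lies in no coordinate hyperplane. Each component is an essential component for the subarrangement supporting it, so the essential components are the pieces from which all resonance varieties are assembled. By work of Libgober--Yuzvinsky \cite{LY} and Falk--Yuzvinsky \cite{FY}, those of dimension $k-1$ come from \emph{$k$-multinets} on $\A$. Geometrically, these are the ways of distributing all the hyperplanes of $\A$, with multiplicities, among $k\geq 3$ completely reducible members of a pencil.

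Assume that $\A$ has rank at least three. The \emph{dimension} of an essential component is then at most $3$, by theorems of Pereira--Yuzvinsky \cite{PY} and Yuzvinsky \cite{Yu}. We are concerned with the \emph{number} of these components. The dual Hesse arrangement
\[
(x^3-y^3)(y^3-z^3)(z^3-x^3)=0
\]
has four, all coming from $3$-nets. In their study of Milnor fibrations, Papadima and Suciu \cite{PS} proved that $\A$ carries at most four $3$-nets, provided that no rank-two flat has multiplicity $6,9,12,\dots$. This leaves open whether the number of essential components of an arbitrary arrangement is bounded at all.

For abstract matroids it is not. Each parallel class of hyperplanes in the affine space $\mathbb F_3^r$ is a $3$-net on the underlying matroid, which therefore carries $(3^r-1)/2$ of them. Over the complex numbers we obtain a bound with no further hypothesis.

\begin{theorem}\label{thm:main}
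The resonance variety of a complex hyperplane arrangement $\A$ of rank at least three has at most $3661$ essential components. More precisely, $\A$ carries
\begin{enumerate}
\item at most $3660$ multinets with three blocks, of which at most $40$ are reduced and at most $4$ are nets;
\item at most one multinet with four blocks.
\end{enumerate}
\end{theorem}

The bound for nets is sharp, and removes the multiplicity hypothesis from the statement quoted above. The bound in (2) is attained by the Hesse arrangement. We have not determined the optimal general constant, and we know of no arrangement with more than four essential components.

\vskip 4pt

After taking a generic plane section, we may regard $\A$ as a line arrangement in $\PP^2$. We work on Hirzebruch's Kummer cover $Y$ of the plane branched along $\A$, whose Galois group $G$ is abelian \cite{Hi}. The space $H^0(Y,\Omega^1_Y)$ carries a Hermitian product $\langle\ ,\ \rangle$, obtained by integrating over the preimage of a general line. For each point $p$ on at least three lines it also carries a semidefinite product $\langle\ ,\ \rangle_p$, obtained by integrating over a curve lying above $p$. With the normalizations of \S\ref{sec:kummer}, they are related as follows.

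\begin{theorem}\label{thm:hodge}
Let $\alpha,\beta\in H^0(Y,\Omega_Y^1)$ be eigenforms of $G$, with arbitrary characters. Then
\[
\sum_p\Bigl(\|\alpha\|_p^2\,\|\beta\|_p^2+|\langle\alpha,\beta\rangle_p|^2\Bigr)\ \leq\ \|\alpha\|^2\,\|\beta\|^2+|\langle\alpha,\beta\rangle|^2 .
\]
\end{theorem}

Let us indicate how Theorem~\ref{thm:main} follows. A $3$-multinet gives a map from $Y$ to the elliptic curve with an automorphism of order three, and hence an eigenform. This construction, and the idea of adding such maps by means of the group law, appear in the work of Libgober \cite{Li} and Cogolludo-Agust\'in--Libgober \cite{CL}. The character of the form records the multiplicities of the multinet modulo $3$. The difficulty is that these may vary from one multinet to another, so a bound for each eigenspace separately does not suffice.

Two observations overcome this. First, forms with different characters are orthogonal for $\langle\ ,\ \rangle$, but they need not be orthogonal for $\langle\ ,\ \rangle_p$, and Theorem~\ref{thm:hodge} keeps these local terms. Second, at a point of small multiplicity the forms of all the multinets together span a space of small dimension, see Proposition~\ref{prop:local}. Langer's version \cite{La} of Hirzebruch's inequality supplies enough points of small multiplicity to bound the dimension of the space spanned globally. A reduction modulo $1-\omega$, where $\omega=e^{2\pi i/3}$, then bounds the number of multinets.

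\section{Preliminaries}

The variety $\RR(\A)$ and the multinets on $\A$ depend only on the flats of rank at most two. We therefore let $\A$ be an arrangement of $n$ lines in $\PP^2$, not all through one point. We fix an equation $\ell_H$ for each $H\in\A$ and write $\mu_p$ for the number of lines through a point $p$. Counting pairs of lines gives
\begin{equation}\label{eq:pairs}
\sum_{\mu_p\geq2}\mu_p(\mu_p-1)=n(n-1).
\end{equation}

\subsection{Multinets and pencils}

\begin{definition}[\cite{FY}]\label{def:multinet}
Consider an unordered partition $\A=\A_1\sqcup\dots\sqcup\A_k$ with $k\geq3$, and positive integers $(m_H)_{H\in\A}$ with greatest common divisor $1$. The \emph{base locus} $\XX$ is the set of points where lines from different blocks meet. These data form a \emph{$k$-multinet} if:
\begin{enumerate}
\item the sum $d=\sum_{H\in\A_j}m_H$ is the same for all $j$;
\item for each $p\in\XX$, the sum $n_p=\sum_{p\in H\in\A_j}m_H$ is the same for all $j$;
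\item each block is connected in the graph where $H\sim L$ when $H\neq L$ and $H\cap L\notin\XX$.
\end{enumerate}
The multinet is \emph{reduced} if all $m_H$ equal $1$, and it is a \emph{net} if all $n_p$ equal $1$.
\end{definition}

We use the following known results. The first two are from \cite{FY}, and the third is from \cite{PY,Yu}.

\begin{theorem}\label{thm:known}
\textup{(1)} For a multinet $\NN$ on $\A$, put $u_j=\sum_{H\in\A_j}m_He_H\in\C^{\A}$ and let $P_{\NN}$ be the span of the differences $u_j-u_1$. Every essential component of $\RR(\A)$ is of the form $P_{\NN}$.

\noindent\textup{(2)} The curves $F_j=\prod_{H\in\A_j}\ell_H^{m_H}$ of a multinet belong to one pencil.

\noindent\textup{(3)} Every multinet on $\A$ has $k\leq4$ blocks.
\end{theorem}

The next fact also goes back to \cite{FY}. We recall the argument in terms of the weighted Laplacian of a block, as in \cite[\S3.2]{AFRS}.

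\begin{lemma}\label{lem:partition}
A multinet on $\A$ is determined by its partition, and also by its base locus.
\end{lemma}

\begin{proof}
The blocks are the connected components of the graph $\sim$, so the partition and the base locus determine each other. Let $r_H=|\XX\cap H|$. Intersecting $H$ with a block not containing it gives $\sum_{p\in\XX\cap H}n_p=d$. Intersecting it with its own block then gives
\[
\sum_{L\sim H}m_L=(r_H-1)\,m_H .
\]
If $m'$ is a second system of multiplicities for the same partition, the ratios $v_H=m'_H/m_H$ thus satisfy $\sum_{L\sim H}m_Hm_L(v_L-v_H)=0$. By the maximum principle, $v$ is constant on each block. The constants agree by Definition~\ref{def:multinet}(1), and they equal $1$ because both systems have greatest common divisor $1$.
\end{proof}

\begin{lemma}\label{lem:langer}
If $\A$ carries a multinet, then $\sum_{\mu_p\geq2}\mu_p\geq n^2/3+n$. Consequently, for all real numbers $a,b>0$,
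\begin{equation}\label{eq:langer}
\sum_{\mu_p\geq2}\mu_p\bigl(a(\mu_p-1)-b\bigr)<\Bigl(a-\frac b3\Bigr)n^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Proposition 11.3.1]{La}, the first inequality holds for every complex line arrangement with $\mu_p\leq2n/3$ for all $p$. We check this hypothesis.

Suppose that $L\in\A_j$ misses $p$. The lines through $p$ which are not in $\A_j$ meet $L$ at distinct base points. Each of these points lies on a line from a third block, and that line misses $p$. Hence, if $s_j$ lines of $\A_j$ pass through $p$, then
\[
n-\mu_p\geq1+\mu_p-s_j .
\]
Some line $L$ does miss $p$. A second block then contains such a line as well: this is clear if $s_j=\mu_p$, and otherwise we have just produced one. For one of these two blocks we have $s_j\leq\mu_p/2$, so $\mu_p<2n/3$. Finally, \eqref{eq:langer} follows from the first inequality and \eqref{eq:pairs}.
\end{proof}

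\subsection{Kummer covers}\label{sec:kummer}

Let $\Sigma$ be the set of points with $\mu_p\geq3$, and let $X$ be the blow-up of $\PP^2$ at $\Sigma$. Denote by $E_p$ the exceptional curves, by $\lambda$ the class of a general line, and by $\widetilde H$ the strict transform of $H\in\A$. The lines through $p$ cut out a set $Z_p\subset E_p$ of $\mu_p$ points.

Fix $N\geq2$. Let $\pi\colon Y\to X$ be the normalization of $X$ in the field obtained by adjoining the $N$-th roots of all quotients $\ell_H/\ell_L$. We recall its structure from \cite{Hi}. The surface $Y$ is smooth and projective, and $\pi$ is a finite Galois cover with group $G\cong(\Z/N)^{n-1}$. For $p\in\Sigma$, the divisor $\pi^*E_p$ is $N$ times a disjoint union of smooth curves, which $G$ permutes transitively. Choose one of them, $\Gamma_p$, and let $G_p$ be its stabilizer. The cover $\Gamma_p\to E_p$ is Galois with group $(\Z/N)^{\mu_p-1}$. It has ramification index $N$ over $Z_p$ and is unramified elsewhere. Hence
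\begin{equation}\label{eq:gamma}
2g(\Gamma_p)-2=N^{\mu_p-1}\Bigl(\mu_p-\frac{\mu_p}{N}-2\Bigr),\qquad \Gamma_p^2=-\frac{|G_p|}{N^2},
\end{equation}
where the second formula comes from $(\pi^*E_p)^2=-|G|$.

For $\alpha,\beta\in H^0(Y,\Omega^1_Y)$ and $p\in\Sigma$, we set
\[
\langle\alpha,\beta\rangle\coloneqq\frac{i}{|G|}\int_{\pi^*\lambda}\alpha\wedge\overline\beta,\qquad
\langle\alpha,\beta\rangle_p\coloneqq\frac{iN}{|G_p|}\int_{\Gamma_p}\alpha\wedge\overline\beta .
\]
Both forms are Hermitian and positive semidefinite. The first one does not depend on the general line chosen, since holomorphic forms on $Y$ are closed. It is definite, because a $1$-form which restricts to zero on the preimage of every general line vanishes. It is also $G$-invariant, so distinct eigenspaces are orthogonal for it.

\begin{definition}
A form $\alpha\in H^0(Y,\Omega^1_Y)$ is \emph{vertical} if it restricts to zero on every component of $\pi^{-1}(\widetilde H)$, for all $H\in\A$.
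\end{definition}

\section{A dimension bound for spaces of vertical forms}

We deduce Theorem~\ref{thm:main} from a statement which makes no reference to multinets.

\begin{theorem}\label{thm:dimension}
Let $W$ be a $G$-invariant space of vertical forms, of dimension $D$. For $p\in\Sigma$, let $\tau_p$ be the dimension of the image of $W$ in $H^0(\Gamma_p,\Omega^1_{\Gamma_p})$. Then
\begin{equation}\label{eq:dimension}
\frac{D}{D+1}\,n^2\ \leq\ \sum_{p\in\Sigma}\frac{\tau_p}{\tau_p+1}\,\mu_p^2 .
\end{equation}
\end{theorem}

Theorems~\ref{thm:hodge} and \ref{thm:dimension} are proved in \S\ref{sec:hodge}. In \S\ref{sec:forms} we attach a vertical form to each $3$-multinet and estimate the ranks $\tau_p$. The count is completed in \S\ref{sec:count}.

\subsection{The Hodge index inequality}\label{sec:hodge}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
On $H^{1,1}(Y)$ consider the Hermitian form
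\[
Q(\eta,\eta')\coloneqq\frac1{|G|}\int_Y\eta\wedge\overline{\eta'} .
\]
On classes pulled back from $X$ it agrees with the intersection form of $X$. In particular $Q(\pi^*\lambda,\pi^*\lambda)=1$, and by the Hodge index theorem $Q$ is negative definite on the orthogonal complement of $\pi^*\lambda$.

Write $\eta_{\alpha\beta}$ for the class of $i\,\alpha\wedge\overline\beta$. Since $\alpha$ is an eigenform, $\eta_{\alpha\alpha}$ is $G$-invariant, so it is pulled back from $X$. Its products with $\pi^*\lambda$ and $\pi^*E_p$ are $\|\alpha\|^2$ and $\|\alpha\|_p^2$. Therefore
\begin{equation}\label{eq:class}
\eta_{\alpha\alpha}=\pi^*\Bigl(\|\alpha\|^2\lambda-\sum_{p\in\Sigma}\|\alpha\|_p^2\,E_p\Bigr),
\end{equation}
and likewise for $\beta$. We have $\overline{\eta_{\alpha\beta}}=\eta_{\beta\alpha}$ and $\alpha\wedge\overline\beta\wedge\beta\wedge\overline\alpha=-\alpha\wedge\overline\alpha\wedge\beta\wedge\overline\beta$. Thus
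\begin{equation}\label{eq:swap}
Q(\eta_{\alpha\beta},\eta_{\alpha\beta})=-Q(\eta_{\alpha\alpha},\eta_{\beta\beta})=-\|\alpha\|^2\|\beta\|^2+\sum_{p\in\Sigma}\|\alpha\|_p^2\|\beta\|_p^2 .
\end{equation}

Next we project $\eta_{\alpha\beta}$ onto $\pi^*\lambda$ and the curves $g\Gamma_p$, where $p\in\Sigma$ and $g\in G/G_p$. These classes are pairwise orthogonal. The group $G$ multiplies $\eta_{\alpha\beta}$ by roots of unity, so by \eqref{eq:gamma}
\[
|Q(\eta_{\alpha\beta},g\Gamma_p)|=\frac{|G_p|}{N|G|}\,|\langle\alpha,\beta\rangle_p|,\qquad Q(g\Gamma_p,g\Gamma_p)=-\frac{|G_p|}{N^2|G|}.
\]
The projection onto $g\Gamma_p$ therefore has square $-\frac{|G_p|}{|G|}|\langle\alpha,\beta\rangle_p|^2$, and there are $|G|/|G_p|$ such curves over $p$. The projection onto $\pi^*\lambda$ has square $|\langle\alpha,\beta\rangle|^2$. The remainder is orthogonal to $\pi^*\lambda$, so its square is at most zero. We obtain
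\[
Q(\eta_{\alpha\beta},\eta_{\alpha\beta})\leq|\langle\alpha,\beta\rangle|^2-\sum_{p\in\Sigma}|\langle\alpha,\beta\rangle_p|^2 ,
\]
and comparison with \eqref{eq:swap} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
We may assume $D>0$. Choose a basis $\alpha_1,\dots,\alpha_D$ of $W$ consisting of eigenforms and orthonormal for $\langle\ ,\ \rangle$. The Gram matrix $M_p=\bigl(\langle\alpha_r,\alpha_s\rangle_p\bigr)$ is positive semidefinite of rank $\tau_p$. Summing Theorem~\ref{thm:hodge} over all ordered pairs $(\alpha_r,\alpha_s)$ yields
\[
\sum_{p\in\Sigma}\Bigl((\tr M_p)^2+\tr(M_p^2)\Bigr)\leq D^2+D .
\]
Since $(\tr M_p)^2\leq\tau_p\tr(M_p^2)$, it follows that
\begin{equation}\label{eq:second}
\sum_{\tau_p>0}\frac{\tau_p+1}{\tau_p}\,(\tr M_p)^2\leq D(D+1).
\end{equation}

Each $\alpha_r$ is vertical, so $\eta_{\alpha_r\alpha_r}$ is orthogonal to $\pi^*\widetilde H$. By \eqref{eq:class}, this says that $\sum_{p\in\Sigma\cap H}\|\alpha_r\|_p^2=1$. Summing over $r$ and $H$ gives
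\[
nD=\sum_{\tau_p>0}\mu_p\tr M_p .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:second},
\[
n^2D^2\leq D(D+1)\sum_{p\in\Sigma}\frac{\tau_p}{\tau_p+1}\,\mu_p^2 .\qedhere
\]
\end{proof}

\subsection{The form of a $3$-multinet}\label{sec:forms}

In this subsection $N=3$. Let $C$ be the smooth projective model of $y^3=t(t-1)$, with the point over $t=\infty$ as origin. Then $C\cong\C/\Z[\omega]$, and the three points over $t=0,1,\infty$ form the subgroup $T=\ker(1-\omega)$. The differential $\theta=dt/y^2$ is holomorphic. Its cube $dt^3/\bigl(t^2(t-1)^2\bigr)$ is invariant up to sign under the group $S_3$ of M\"obius transformations permuting $0,1,\infty$.

Fix a line $H_0\in\A$. Given a $3$-multinet $\NN$, number its blocks so that $H_0\in\A_3$. By Theorem~\ref{thm:known}(2), we can rescale the $F_j$ so that $F_1+F_2+F_3=0$. Put $f=-F_1/F_3$. The function $f(f-1)=-F_1F_2/F_3^2$ is a cube on $Y$, so $f$ lifts to a nonconstant rational map
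\[
\varphi_{\NN}\colon Y\longrightarrow C .
\]
This map is a morphism, because $Y$ is smooth and $C$ is an elliptic curve. We define
\[
\alpha_{\NN}\coloneqq\varphi_{\NN}^*\theta .
\]
This is an eigenform, whose character $\chi_{\NN}$ depends only on the residues of the $m_H$ modulo $3$. According as $H$ lies in $\A_1$, $\A_2$ or $\A_3$, the map $\varphi_{\NN}$ contracts $\pi^{-1}(\widetilde H)$ to the point of $T$ over $0$, $1$ or $\infty$. In particular, $\alpha_{\NN}$ is vertical.

\begin{lemma}\label{lem:lattice}
If the forms of $s$ distinct $3$-multinets on $\A$ span a space of dimension $h$, then $s\leq(3^h-1)/2$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the $\Z[\omega]$-module of morphisms $Y\to C$ generated by the $s$ maps $\varphi_{\NN}$. Every $\varphi\in\Lambda$ sends $\pi^{-1}(\widetilde H_0)$ to the origin, so it is determined by $\varphi^*\theta$. After scaling $\theta$ to have period lattice $\Z[\omega]$, we get an embedding $\Lambda\subseteq H^1(Y,\Z[\omega])$. Elements of this module which are independent over $\Z[\omega]$ remain independent over $\C$ in $H^1(Y,\C)$. Hence $\Lambda$ is free of rank $h$.

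Each $\varphi\in\Lambda$ contracts every $\pi^{-1}(\widetilde H)$ to a point of $T$. This defines a homomorphism $\Lambda\to T^{\A}$ which factors through $\Lambda/(1-\omega)\Lambda$, a group of order $3^h$. The images of $\varphi_{\NN}$ and $-\varphi_{\NN}$ are two distinct nonzero functions on $\A$, whose level sets are the blocks of $\NN$. Lemma~\ref{lem:partition} now gives $2s\leq3^h-1$.
\end{proof}

We next restrict $\alpha_{\NN}$ to $\Gamma_p$. If $p$ is not a base point, then $f$ is constant on $E_p$ and the restriction is zero. If $p$ is a base point, the initial forms of $F_1,F_2,F_3$ at $p$ are pairwise coprime of degree $n_p$, and their sum is zero. Thus $f$ induces a map
\[
f_p\colon E_p\longrightarrow\PP^1,\qquad \deg f_p=n_p,\qquad f_p^{-1}\{0,1,\infty\}=Z_p .
\]
The Riemann--Hurwitz formula gives $3n_p-\mu_p\leq2n_p-2$, so that
\begin{equation}\label{eq:RH}
n_p+2\leq\mu_p\leq3n_p .
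\end{equation}
By the invariance of $\theta^3$, the restriction of $\alpha_{\NN}$ to $\Gamma_p$ is determined up to a scalar by the class of $f_p$ modulo $S_3$. We call this class the \emph{type} of $\NN$ at $p$.

\begin{proposition}\label{prop:local}
Let $W$ be spanned by the forms of some $3$-multinets on $\A$, and let $p\in\Sigma$.
\begin{enumerate}
\item For $\mu_p=3,4,5,6$, one has respectively $\tau_p\leq1,\ 2,\ 5,\ 244$.
\item If all these multinets have the same character, then $\tau_p+1\leq2\mu_p/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:gamma}, the genus of $\Gamma_p$ is $1$ for $\mu_p=3$ and $244$ for $\mu_p=6$. In the other two cases we count types. Observe that if $f_p$ is a Galois cover, then its type is determined by its Galois group, which is a subgroup of the stabilizer $\Aut(Z_p)\subset\Aut(E_p)$ of $Z_p$.

\smallskip
\noindent\emph{The case $\mu_p=4$.} By \eqref{eq:RH} we have $n_p=2$, and the three special fibres have $1,1,2$ points. So $f_p$ is the quotient by an involution which fixes two points of $Z_p$ and exchanges the other two. These two pairs are harmonic. Four points can be split into harmonic pairs in at most one way, and an involution is determined by its fixed points. There are therefore at most two types.

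\smallskip
\noindent\emph{The case $\mu_p=5$.} If a five-point set in $\PP^1$ has an automorphism of order at least $3$, then inspection of the orbits shows that it is projectively equivalent to one of
\[
\{0,\infty\}\cup\{x^3=1\},\qquad\{\infty\}\cup\{x^4=1\},\qquad\{x^5=1\}.
\]
Their groups are $S_3$, $\Z/4$ and the dihedral group of order $10$, and each of the three sets has a cross-ratio outside $\mathbb Q$. Any other five-point set has a group of order at most $2$, since a Klein four-group acting faithfully on $\PP^1$ has only orbits of even size. In all cases, $\Aut(Z_p)$ has at most five subgroups of order $2$ or $3$.

By \eqref{eq:RH}, $n_p$ equals $2$ or $3$. The map $f_p$ is Galois if $n_p=2$, and also if $n_p=3$ and the special fibres have $1,1,3$ points. If only such maps occur, there are at most five types.

The remaining possibility is that $n_p=3$ and the special fibres have $1,2,2$ points. In suitable coordinates on source and target, $f_p$ is then $x^3-3x$, and $Z_p=\{\infty,\pm1,\pm2\}$. All cross-ratios are rational, so $\Aut(Z_p)=\{x\mapsto\pm x\}$. The totally ramified point of any such cubic map must be the unique point of $Z_p$ fixed by this group. The coordinate $x$ is then unique up to sign, so there is just one non-Galois type. For this set $Z_p$ there are at most two types in all.

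\smallskip
(2) Choose a coordinate $x$ on $E_p$ with $\infty\notin Z_p$. The holomorphic forms on $\Gamma_p$ with a given character of the Galois group are
\[
\frac{R(x)\,dx}{\prod_{z\in Z_p}(x-z)^{a_z}},\qquad R\in\C[x],\quad\deg R\leq\sum_z a_z-2,
\]
where the exponents $a_z\in\{0,\frac13,\frac23\}$ are determined by the character and have integral sum. This space has dimension $\max\{0,\sum_z a_z-1\}\leq2\mu_p/3-1$.
\end{proof}

\subsection{The number of multinets on an arrangement}\label{sec:count}

We now combine Theorem~\ref{thm:dimension} with Lemma~\ref{lem:langer}. Put $\tau_p=0$ at double points. If $\A$ carries a multinet and $a,b>0$, these two results give the implication
\begin{equation}\label{eq:criterion}
\frac{\mu_p\tau_p}{\tau_p+1}\leq a(\mu_p-1)-b\ \text{ whenever }\mu_p\geq2
\quad\Longrightarrow\quad\frac D{D+1}<a-\frac b3 .
\end{equation}

\begin{proposition}\label{prop:spans}
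The forms of all $3$-multinets on $\A$ span a space of dimension at most $366$. Those with a given character span a space of dimension at most $4$, and those of the $3$-nets span a space of dimension at most $2$.
\end{proposition}

\begin{proof}
We may assume that $\A$ carries a $3$-multinet. Each of the spaces in question is spanned by vertical eigenforms, so Theorem~\ref{thm:dimension} applies to it.

\smallskip
\noindent\emph{All multinets.} Set $\varepsilon=2/245$, $a=\frac32-\varepsilon$ and $b=\frac32-2\varepsilon$. Proposition~\ref{prop:local}(1) gives the following comparison.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
\mu_p&2&3&4&5&6&7\\ \hline
\text{upper bound for }\mu_p\tau_p/(\tau_p+1)&0&\frac32&\frac83&\frac{25}6&6-3\varepsilon&7\\
a(\mu_p-1)-b&\varepsilon&\frac32&3-\varepsilon&\frac92-2\varepsilon&6-3\varepsilon&\frac{15}2-4\varepsilon
\end{array}
\]
Since $a>1$, the inequality $\mu_p\leq a(\mu_p-1)-b$ persists for all $\mu_p\geq7$. By \eqref{eq:criterion},
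\[
\frac D{D+1}<1-\frac\varepsilon3=1-\frac2{735},
\]
that is, $D\leq366$.

\smallskip
\noindent\emph{A fixed character.} By Proposition~\ref{prop:local}(2), we have $\mu_p\tau_p/(\tau_p+1)\leq\mu_p-\frac32$, and this also holds at double points. Taking $a=1$ and $b=\frac12$ in \eqref{eq:criterion} yields $D/(D+1)<5/6$, so $D\leq4$.

\smallskip
\noindent\emph{Nets.} All base points of a $3$-net are triple points. Hence $\tau_p\leq1$ if $\mu_p=3$, and $\tau_p=0$ otherwise. By \eqref{eq:pairs} there are fewer than $n^2/6$ triple points. Thus \eqref{eq:dimension} gives $D/(D+1)<\frac92\cdot\frac16=\frac34$, so $D\leq2$.
\end{proof}

For the dual Hesse arrangement we have $n=9$, $D=2$ and twelve triple points. Both sides of \eqref{eq:dimension} then equal $54$, so Theorem~\ref{thm:dimension} is sharp.

\begin{proposition}\label{prop:four}
The arrangement $\A$ carries at most one $4$-multinet.
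\end{proposition}

\begin{proof}
We now take $N=2$. The pencil of a $4$-multinet is given by a function $f=cF_1/F_4$, with the four blocks lying over $0,1,\kappa,\infty$ for some $\kappa\in\C$. The function $f(f-1)(f-\kappa)$ is a constant multiple of $F_1F_2F_3/F_4^3$, so it is a square on $Y$. As before, we obtain a morphism from $Y$ to the elliptic curve $y^2=t(t-1)(t-\kappa)$, and the pull-back of $dt/y$ is a vertical eigenform. Its restriction to $\Gamma_p$ is nonzero exactly when $p$ is a base point. By Lemma~\ref{lem:partition}, two distinct $4$-multinets would therefore give a space $W$ with $D=2$.

At a base point, the Riemann--Hurwitz formula now reads $2n_p+2\leq\mu_p\leq4n_p$. Hence $\tau_p=0$ unless $\mu_p=4$ or $\mu_p\geq6$. If $\mu_p=4$, then $\Gamma_p$ has genus one by \eqref{eq:gamma}, so $\tau_p\leq1$. If $\mu_p\geq6$, we use $\tau_p\leq D=2$. In every case
\[
\frac{\mu_p\tau_p}{\tau_p+1}\leq\mu_p-2 .
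\]
With $a=b=1$, the implication \eqref{eq:criterion} gives $\frac23<\frac23$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each character $\chi$, let $h_\chi$ be the dimension of the span of the forms of the $3$-multinets with $\chi_{\NN}=\chi$. Proposition~\ref{prop:spans} says that $h_\chi\leq4$ and $\sum_\chi h_\chi\leq366$. Since $(3^h-1)/2\leq10h$ for $0\leq h\leq4$, Lemma~\ref{lem:lattice} bounds the number of $3$-multinets by
\[
\sum_\chi\frac{3^{h_\chi}-1}2\leq10\sum_\chi h_\chi\leq3660 .
\]
The reduced $3$-multinets all have the same character, so there are at most $(3^4-1)/2=40$ of them. Likewise, there are at most $(3^2-1)/2=4$ nets. This proves (1), and (2) is Proposition~\ref{prop:four}. By Theorem~\ref{thm:known}, every essential component of $\RR(\A)$ arises from one of these at most $3661$ multinets.
\end{proof}

\begin{thebibliography}{AFRS}

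\bibitem[AFRS]{AFRS} M. Aprodu, G. Farkas, C. Raicu and A. Suciu, \emph{Suciu's Conjecture on hyperplane arrangements}, arXiv preprint, 2026.

\bibitem[CL]{CL} J. I. Cogolludo-Agust\'in and A. Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. \textbf{697} (2014), 15--55.

\bibitem[FY]{FY} M. Falk and S. Yuzvinsky, \emph{Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. \textbf{143} (2007), 1069--1088.

\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic and Geometry, Vol. II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 113--140.

\bibitem[La]{La} A. Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. \textbf{86} (2003), 358--396.

\bibitem[Li]{Li} A. Libgober, \emph{On combinatorial invariance of the cohomology of the Milnor fiber of arrangements and the Catalan equation over function fields}, in: Arrangements of Hyperplanes, Sapporo 2009, Adv. Stud. Pure Math. \textbf{62} (2012), 175--187.

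\bibitem[LY]{LY} A. Libgober and S. Yuzvinsky, \emph{Cohomology of the Orlik--Solomon algebras and local systems}, Compos. Math. \textbf{121} (2000), 337--361.

\bibitem[PS]{PS} S. Papadima and A. Suciu, \emph{The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. \textbf{114} (2017), 961--1004.

\bibitem[PY]{PY} J. V. Pereira and S. Yuzvinsky, \emph{Completely reducible hypersurfaces in a pencil}, Adv. Math. \textbf{219} (2008), 672--688.

\bibitem[Yu]{Yu} S. Yuzvinsky, \emph{A new bound on the number of special fibers in a pencil of curves}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1641--1648.

\end{thebibliography}

\end{document}
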